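\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\e{\varepsilon}
\def\p{\partial}
\def\a{\alpha}
\def\b{\beta}
\def\o{\overline}
\def\M{{\cal M}}
\def\K{{\cal K}}
\def\U{{\cal U}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]

\title{Blow-up of small solutions of focusing wave equations
with the Strauss exponent\\ in dimensions four to thirteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\footnotesize
Small solutions of $u_{tt}-\Delta u=|u|^p$ can blow up when $p$ is the Strauss
exponent. In four or more space dimensions the proofs depend on the sign of
$|u|^p$, and they do not apply to the focusing term $|u|^{p-1}u$.

We prove the blow-up for the focusing term at the Strauss exponent in
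dimensions $4\le n\le13$. It occurs for all small multiples of generic radial,
smooth, compactly supported data. We also compute the limit of
$\e^{p(p-1)}\log T(\e)$, where $T(\e)$ is the lifespan. The main tool is a
positivity principle which survives the derivative loss in Duhamel's formula:
the nonlinear flow preserves multiple monotonicity in $1/r$ along outgoing
light cones.
\end{abstract}

\section{Introduction}
Let us consider the initial value problem
\begin{equation}\label{IVP}
\left\{\begin{array}{l}
u_{tt}-\Delta u=F(u)\quad\mbox{in}\ \R^n\times[0,\infty),\\
u(x,0)=\e f(x),\ u_t(x,0)=\e g(x),
\end{array}\right.
\end{equation}
where $f,g\in C_0^\infty(\R^n)$ are real-valued, $\e>0$ is small, and $F(u)$ is
$|u|^p$ or $|u|^{p-1}u$. We write $T(\e)$ for the lifespan. According to the
conjecture of Strauss \cite{St}, global existence and blow-up are separated by
the positive root $p_0(n)$ of
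\begin{equation}\label{quad}
(n-1)p^2-(n+1)p-2=0.
\end{equation}
The table lists the main contributions for $F(u)=|u|^p$.
\begin{center}\small
\begin{tabular}{|c||c|c|c|}
\hline
& blow-up, $p<p_0(n)$ & blow-up, $p=p_0(n)$ & existence, $p>p_0(n)$\\
\hline\hline
$n=2$ & Glassey \cite{Ga} & Schaeffer \cite{Sc} & Glassey \cite{Gb}\\
\hline
$n=3$ & John \cite{J} & Schaeffer \cite{Sc} & John \cite{J}\\
\hline
$n\ge4$ & Sideris \cite{Si} &
\begin{tabular}{c}Yordanov \& Zhang \cite{YZ},\\ Zhou \cite{Z}\end{tabular} &
\begin{tabular}{c}Georgiev, Lindblad\\ \& Sogge \cite{GLS}\end{tabular}\\
\hline
\end{tabular}
\end{center}
For $p=p_0(n)$ and $n\ge4$, the order of $\log T(\e)$ is $\e^{-p(p-1)}$. The
lower bound is due to Lindblad and Sogge \cite{LS}, for $n\le8$ or radial data.
The upper bound, for nonnegative data, is due to Takamura and Wakasa \cite{TW11}.

The existence theorems do not distinguish $|u|^{p-1}u$ from $|u|^p$. When
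$n\le3$ the fundamental solution is positive, so suitable data give nonnegative
solutions, and the blow-up theorems hold for both terms as well. When $n\ge4$
this is no longer true. Duhamel's formula contains derivatives of $F(u)$, and
small solutions change sign. The proofs in \cite{Si,YZ,Z,TW11} avoid this
difficulty by integrating the equation against positive functions and using
$F(u)\ge0$.

For $F(u)=|u|^{p-1}u$ in high dimensions, blow-up is known for data of negative
energy by Levine \cite{Le}, and for slowly decaying data; see Rammaha, Takamura,
Uesaka and Wakasa \cite{RTUW} and the references there. Neither class contains
small compactly supported data. To our knowledge, it has been open in every
dimension $n\ge4$ whether such data can blow up when $p=p_0(n)$.

In this paper we answer this question affirmatively for $4\le n\le13$. Agemi,
Kubota and Takamura \cite{AKT} and Takamura and Wakasa \cite{TW14} studied a
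model in which the derivatives of $F(u)$ are deleted from Duhamel's formula.
The remaining operator is positive, and the pointwise iteration of John \cite{J}
applies to it. We use a deletion of this kind for the true equation. If the
derivatives are taken with respect to $-1/r$ along outgoing light cones, there
is a class of solutions for which the deleted terms have a favorable sign.
The solution of (\ref{IVP}) is not in this class, but we show that it
approaches a member of the class while both are small. It then follows that
member until its energy inside a light cone is negative.

The plan is as follows. Section 2 contains the main theorem and the integral
equation. Section 3 sets up a weighted $L^\infty$ space. The positivity
principle is proved in section 4 and an a priori estimate in section 5.
Sections 6 and 7 give the lower and the upper bound of the lifespan.

\section{Main theorem and integral equation}
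Throughout the rest of the paper,
\[
4\le n\le13,\quad p=p_0(n),\quad F(u)=|u|^{p-1}u,\quad
k=\frac{n-1}{2},\quad \nu=\frac1p.
\]
Then $1<p\le2$, $1/2\le\nu<1$ and $k-\nu\ge1$. Equation (\ref{quad}) reads
$k(p-1)=1+\nu$. Since $n\le13$, we also have
\begin{equation}\label{range}
p<\frac{n}{n-3},\qquad p-\nu>\frac12.
\end{equation}

A solution on $[0,T)$ means $u\in C([0,T);H^1)\cap C^1([0,T);L^2)$ which
satisfies (\ref{IVP}) and $F(u)\in L^1_{loc}([0,T);L^2)$. The lifespan $T(\e)$
is the supremum of such $T$. For zero data and time intervals of length at most
one, the $L^2_tL_x^{2n/(n-3)}$ Strichartz estimate \cite{KT}, the energy
estimate and (\ref{range}) give
\begin{equation}\label{Str}
\|w\|_{L^p_tL^{2p}_x}\le C\|w_{tt}-\Delta w\|_{L^1_tL^2_x}.
\end{equation}
Hence solutions are unique. Classical solutions with compact support belong to
this class.

Let $f,g$ be radial, and let $u^0$ be the free wave with data $(f,g)$. We define
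its radiation field and a number $m_0$ by
\[
G(s)=\lim_{r\to\infty}r^ku^0(r,r+s),\qquad m_0=\int_\R|G(s)|^{p-1}G(s)\,ds.
\]
It is classical that $G$ is smooth, that $|G(s)|\le C(1+|s|)^{-k}$, and that
$G\not\equiv0$ unless $f\equiv g\equiv0$; see \cite[Chapter 6]{H}.

\begin{thm}\label{thm:main}
Let $4\le n\le13$, $p=p_0(n)$ and $F(u)=|u|^{p-1}u$. Assume that
$f,g\in C_0^\infty(\R^n)$ are radial and $m_0\neq0$. Then $T(\e)<\infty$ for all
sufficiently small $\e>0$, and
\begin{equation}\label{limit}
\lim_{\e\to+0}\e^{p(p-1)}\log T(\e)=\frac{2^{p-1}}{(p-1)\kappa^p|m_0|^{p-1}},
\qquad
\kappa=\frac{\Gamma(\nu)\Gamma(k-\nu)}{\Gamma(1-\nu)\Gamma(k+\nu)}.
\end{equation}
\end{thm}
For $u_{tt}-\Delta u=|u|u$ in four space dimensions, this says that
$\e^2\log T(\e)\to2/|m_0|$. The assumption on $m_0$ is generic.

\begin{prop}
Radial data with $m_0\neq0$ are open and dense among radial data in
$C_0^\infty\times C_0^\infty$.
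\end{prop}
{\bf Proof.} Openness follows from the continuity of $m_0$. The radiation fields
of such data form a nonzero real subspace $V$ of $L^1(\R)$, which is invariant
under translations and dilations. So their Fourier transforms have no common
zero other than the origin.

Let $0\not\equiv G\in V$. The derivative of $m_0$ at $G$ in the direction
$H\in V$ is $p\int|G|^{p-1}H\,ds$. Suppose that it vanishes for all $H$. By
Wiener's theorem, the bounded function $|G|^{p-1}$ has spectrum in $\{0\}$, so it
is constant. This is impossible, because it tends to zero at infinity. Hence
$m_0$ cannot vanish on an open set. \hfill$\Box$

\begin{rem}
The restriction $n\le13$ is used only in (\ref{range}) and in Lemma
\ref{lem:power}. We do not settle the case $n\ge14$, and we do not treat
nonradial data.
\end{rem}

Since $F$ is odd, we may assume $m_0>0$. Let the data be supported in
$|x|\le R$. We translate time so that they are given at $t_0=R+1$, and set
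\[
\a=t+r,\quad\b=t-r,\quad d=\a-\b,\quad\phi=2^{-\nu}r^ku.
\]
Then $\phi$ is supported in $\b\ge1$, and the equation becomes
\begin{equation}\label{null}
P\phi:=\phi_{\a\b}+k(k-1)d^{-2}\phi=d^{-1-\nu}F(\phi).
\end{equation}
It is invariant under $\phi\mapsto b^\nu\phi(b\a,b\b)$ for $b>0$.

We recall the radial form of Duhamel's formula. It follows from the Hankel
transform and Macdonald's integral \cite[\S13.46]{W}. The retarded solution of
$P\psi=S$, with $S$ supported in $\b\ge0$, is
\begin{equation}\label{Duh}
\psi(\a,\b)=\int_0^\b K_{\b'}[S(\cdot,\b')](\a,\b)\,d\b',\qquad
K_{\b'}[\sigma](\a,\b)=\int_{\b'}^\a\K(z)\sigma(\a')\,d\a'.
\end{equation}
Here $d'=\a'-\b'$ and $z=(\a-\b')(\a'-\b)/(dd')\le1$. In terms of Legendre
functions,
\[
\K(z)=P_{k-1}(2z-1)\quad(z>0),\qquad
\K(z)=\frac2\pi\sin(k\pi)\,Q_{k-1}(1-2z)\quad(z<0).
\]
Their standard asymptotics give
\begin{equation}\label{kernel}
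|\K(z)|+|z\K'(z)|\le C\omega(z),\qquad
\omega(z)=\left\{\begin{array}{ll}1+|\log|z||&(|z|\le1),\\
|z|^{-k}&(|z|\ge1).\end{array}\right.
\end{equation}
The function $\omega$ is integrable and decreasing in $|z|$.

Let $\phi^0=2^{-\nu}r^ku^0$ for $t\ge t_0$, let $\phi^0=0$ for $t<t_0$, and put
$\Phi=K_0[(\a')^{-1-\nu}]$. We shall study the integral equation
\begin{equation}\label{IE}
\phi=\e\phi^0+\mu\Phi+\int_1^\b K_{\b'}\big[(d')^{-1-\nu}F(\phi(\cdot,\b'))\big]d\b'
\qquad(\a>\b\ge1)
\end{equation}
in two cases. The case $\mu=0$ is the problem (\ref{IVP}). The case $\e=0$,
$\mu>0$ provides the comparison solutions, which we denote by $\o\phi$.

\section{Weighted $L^\infty$ space}
We write $\phi_\infty(\b)=\lim_{\a\to\infty}\phi(\a,\b)$, and define a norm on
each outgoing cone by
\[
\|\phi\|_\b=\sup_{\a>\b}\frac{\a\b^\nu}{d}|\phi(\a,\b)|
+\sup_{\a>\b}\a^\nu|\phi(\a,\b)-\phi_\infty(\b)|.
\]
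It is compatible with the scaling of (\ref{null}). By the conformal
compactification \cite[Chapter 6]{H}, $(\a\b)^ku^0$ is a bounded Lipschitz
function of $(1/\a,1/\b)$ for $t\ge t_0$ and $\b\ge1$. Therefore
\begin{equation}\label{free}
\|\phi^0\|_\b\le C\b^{\nu-k}\le C\b^{-1},\qquad
\int_1^\infty F(\phi^0_\infty)\,d\b=\frac{m_0}2.
\end{equation}

\begin{lem}[Basic estimate]\label{lem:basic}
Let $0\le\b'<\b$ and $h=\b-\b'$.

{\rm(i)} If $\gamma\in\{\nu,1\}$, $\b'\le\b/2$ and $|\sigma|\le(d')^{-1-\gamma}$,
then $\|K_{\b'}[\sigma]\|_\b\le C\b^{\nu-\gamma}$.

{\rm(ii)} If $|\sigma|\le(d')^{-\nu}/\a'$, then
$\|K_{\b'}[\sigma]\|_\b\le C(\b/h)^\nu$.
\end{lem}
{\bf Proof.} Put $\theta=d/(d+h)$, so that $d'=h/(1-\theta z)$. Changing the
variable to $z$, we find
\begin{equation}\label{zint}
\int_{\b'}^\a\frac{\omega(z)\,d\a'}{(d')^{1+\gamma}}
=\theta h^{-\gamma}\int_{-\infty}^1\frac{\omega(z)\,dz}{(1-\theta z)^{1-\gamma}}
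\le\left\{\begin{array}{ll}C\theta h^{-\gamma}&(0<\gamma\le1),\\
C\theta(d+h)^{-\gamma}&(\gamma<0).\end{array}\right.
\end{equation}
The first case includes $\a=\infty$, where $\theta=1$ and $z$ is replaced by
$z_\infty=\theta z=(\a'-\b)/d'$.

Let $|\sigma|\le(d')^{-1-\gamma}$ with $0<\gamma\le1$, and let $\a\ge2\b$. Then
$\theta\ge1/2$, and (\ref{kernel}) gives
$|\K(z)-\K(z_\infty)|\le C(1-\theta)\omega(z_\infty)$ for $\a'<\a$. For
$\a'>\a$ we have $z_\infty\ge1/2$, so $\K(z_\infty)$ is bounded. Hence
\begin{equation}\label{hol}
\big|K_{\b'}[\sigma](\a,\b)-K_{\b'}[\sigma]_\infty(\b)\big|
\le C(1-\theta)h^{-\gamma}+C(\a-\b')^{-\gamma}\le C\a^{-\gamma}.
\end{equation}
For $\a\le2\b$, the second part of the norm is controlled by the first part.
Since $\theta\le2d/\a$ when $\b'\le\b/2$, this proves (i).

In (ii) we have $|\sigma|\le(d')^{-1-\nu}$. So (\ref{zint}) and (\ref{hol}) give
the claim unless $\b'>\b/2$ and $\a\le2\b$. In that case
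$|\sigma|\le2(d')^{-\nu}/\b$, and (\ref{zint}) with $\gamma=\nu-1$ yields
$|K_{\b'}[\sigma]|\le C(d/\a)h^{-\nu}$. \hfill$\Box$

\medskip
In particular, $\|\Phi\|_\b\le C$. For two functions $\phi,\psi$ on the cone
with parameter $\b'>0$, put
\[
\Psi=F(\phi)-F(\psi),\qquad
A=\frac1{\b'}\big(\|\phi\|_{\b'}+\|\psi\|_{\b'}\big)^{p-1}\|\phi-\psi\|_{\b'}.
\]
Note that $\nu p=1$, that $\nu(p-1)=1-\nu\le\nu$, and that $F'$ is H\"older
continuous of order $p-1$. Thus
\begin{equation}\label{Psi}
|\Psi|\le CA\frac{d'}{\a'},\qquad
|\Psi-\Psi_\infty|\le CA\left(\frac{\b'}{\a'}\right)^{1-\nu}.
\end{equation}
By Lemma \ref{lem:basic} (ii),
\begin{equation}\label{crude}
\big\|K_{\b'}[(d')^{-1-\nu}\Psi]\big\|_\b\le CA(1-\b'/\b)^{-\nu}.
\end{equation}
The singularity on the right is integrable. So the contraction mapping principle
on successive $\b$-intervals gives a unique maximal solution of (\ref{IE}) with
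$\|\phi\|_\b$ locally bounded. It continues as long as this norm is bounded, and
it depends continuously on $\mu$. By dominated convergence in the variable $z$,
the functions $\phi-\e\phi^0$ and $\phi_\infty$ are continuous. If $\mu=0$, then
$\phi=0$ for $t<t_0$.

\begin{lem}\label{lem:ident}
Suppose that the solution $\phi$ of (\ref{IE}) with $\mu=0$ exists for
$\b\le b$. Then $T(\e)+t_0\ge b$. Moreover, $\phi=2^{-\nu}r^ku$ in the part of
$\Omega=\{\b\le b\}$ where $t_0\le t<T(\e)+t_0$.
\end{lem}
{\bf Proof.} Since $|\phi|\le Cr$, the second inequality in (\ref{range}) shows
that ${\bf1}_\Omega F(2^\nu r^{-k}\phi)$ is bounded in $L^2(\R^n)$, locally in
time. Let $w$ be the global solution of the linear equation with this source and
the data in (\ref{IVP}). By (\ref{Duh}), $w=2^\nu r^{-k}\phi$ in $\Omega$. So
$w$ solves $w_{tt}-\Delta w={\bf1}_\Omega F(w)$, and it solves (\ref{IVP}) for
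$t<b$.

The linear solution with the same data and the source ${\bf1}_\Omega F(u)$
equals $u$ in $\Omega$, by the finite propagation speed. It therefore solves the
same truncated equation, and (\ref{Str}) shows that it equals $w$. \hfill$\Box$

\section{Positivity principle}
For an integer $j\ge1$, let $\M_j$ be the set of continuous functions $v$ on
$(-\infty,0)$ such that $v,v',\dots,v^{(j)}\ge0$ in the sense of distributions.
Up to a reflection, these are the multiply monotone functions of Williamson
\cite{Wi}. The set $\M_j$ is a convex cone, closed under locally uniform
convergence. Convolution with mollifiers supported in $(0,\infty)$ approximates
each $v\in\M_j$ from below by smooth elements of $\M_j$.

Inequalities like the next one, for powers of completely monotone functions,
were studied by Lorch and Newman \cite{LN} and van Haeringen \cite{vH}. We need
a version with finitely many derivatives.

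\begin{lem}\label{lem:power}
If $1\le j\le5$, $1\le p\le2$ and $v\in\M_j$, then $v^p\in\M_j$.
\end{lem}
{\bf Proof.} We may assume that $v$ is smooth and positive. The case $j=1$ is
clear. By induction, it suffices to prove $(v^p)^{(j)}\ge0$. For
$0\le i\le j-1$, Taylor's formula from $-\infty$ gives
\[
(j-1-i)!\,v^{(i)}(x)=\int_{-\infty}^x(x-y)^{j-1-i}v^{(j)}(y)\,dy,
\]
where a nonnegative constant must be added when $i=0$. By the Schwarz
inequality, this sequence is log-convex in $i$.

Fix $x$. If $v'(x)=0$, all derivatives of $v$ vanish at $x$. Otherwise, after
multiplying $v$ by a constant and dilating the variable, we may assume that
\[
v^{(i)}(x)=\frac{(j-1)!}{(j-1-i)!}\,a_i,\qquad a_0=a_1=1.
\]
Put $a=a_2$. Log-convexity gives $a\ge1$, $a_3\ge a^2$ and $a_4\ge a_3^2/a$,
as far as these numbers are defined.

Write $s=2-p\in[0,1]$ and $(v^p)^{(j)}(x)=pv^{(j)}(x)+p(p-1)Z_j$. The chain
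rule yields $Z_2=1$, $Z_3=12a-8s>0$, and
\[
Z_4=72a_3+108a^2-324sa+81s(1+s)\ge18a^2+162(a-s)^2>0.
\]
It also yields
\[
\frac{Z_5}{32}=15a_4+(90a-120s)a_3-270sa^2+240s(1+s)a-32s(1+s)(2+s).
\]
The function $15a_3^2/a+(90a-120s)a_3$ is increasing for $a_3\ge a^2$. So, with
$y=a-s\ge0$,
\begin{align*}
\frac{Z_5}{32}&\ge105a^3-390sa^2+240s(1+s)a-32s(1+s)(2+s)\\
&=3y(35y^2-25sy+5s^2)+3s^3+16s(1-s)(15a-4-10s).
\end{align*}
The quadratic form in $(y,s)$ is positive definite, and $15a-4-10s\ge1$. Hence
$Z_5\ge0$. \hfill$\Box$

\medskip
Let $J=[n/2]-1\le5$. This is the least integer with $J\ge k-1$. We say that a
function $\psi$ is {\it admissible} on the cone $\b$ if
$x\mapsto\psi(\b-1/x,\b)$ belongs to $\M_J$. Here $x=-1/d$, so we differentiate
in the inverse radius, as Newman and Penrose \cite{NP} did for their
conservation laws. An admissible function is nonnegative and nondecreasing
in $\a$.

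For $\xi>\b$ we set
\[
e_\xi(\a,\b)=\left(\frac{(\a-\xi)_+(\xi-\b)}{\a-\b}\right)^{k-1}
=(\xi-\b)^{2k-2}\left(x+\frac1{\xi-\b}\right)_+^{k-1},
\]
and we set $e_\xi=0$ for $\xi\le\b$. The last expression shows that $e_\xi$ is
admissible.

\begin{lem}\label{lem:pos}
Let $v\in\M_J$ be bounded, let $\sigma=(d')^{-1-\nu}v(-1/d')$, and let $\b>\b'$.
Then $K_{\b'}[\sigma]$ is admissible on the cone $\b$, and
\begin{equation}\label{pos}
K_{\b'}[\sigma](\a,\b)\ge c_0\int_\b^\a\frac{e_\xi(\a,\b)}{(\xi-\b')^{k+\nu}}\,
v\left(\frac{-1}{\xi-\b'}\right)d\xi,\qquad
c_0=\frac{\Gamma(k-\nu)}{\Gamma(k)\Gamma(1-\nu)}.
\end{equation}
Equality holds if $v\equiv1$.
\end{lem}
{\bf Proof.} By translation and approximation, we may assume that $\b'=0$ and
that $v$ is smooth. We first claim that
\begin{equation}\label{repro}
K_0[\p_\a e_\xi(\cdot,0)](\a,\b)=e_\xi(\a,\b)\quad\mbox{for almost every}\ \xi>0.
\end{equation}
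For $Z\in C_0^\infty((0,\infty))$, the function
\[
\psi=\int e_\xi Z(\xi)\,d\xi=d^k\int_0^1Z(\b+sd)\{s(1-s)\}^{k-1}ds
\]
is a constant multiple of $r^k\int_{|\zeta|=1}Z(t+r\zeta_1)\,dS_\zeta$, which is
$r^k$ times a smooth free wave. Let $\chi$ be smooth, with $\chi=0$ on
$(-\infty,0]$. Then $P(\chi(\b)\psi)=\chi'(\b)\psi_\a$, so (\ref{Duh}) represents
$\chi\psi$. Letting $\chi$ tend to the Heaviside function, we get
$\psi=K_0[\psi_\a(\cdot,0)]$. As $Z$ is arbitrary, (\ref{repro}) follows.

Next we expand $\sigma$ in the functions $\p_\a e_\xi(\cdot,0)$. Put
$q(x)=|x|^{\nu-1}$ and $V=qv$, so that $\sigma(\a)=\a^{-2}V(-1/\a)$. All
derivatives of $q$ are positive. Hence $V\in\M_J$, and $V(-\infty)=0$. Let
$I^\gamma$ be the Riemann--Liouville integral from $-\infty$. By Taylor's formula
and Tonelli's theorem,
\[
V=I^{k-1}w,\qquad w=I^{J-k+1}V^{(J)}\ge0.
\]
We claim that
\begin{equation}\label{drop}
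w\ge v\,I^{J-k+1}q^{(J)}=\frac{\Gamma(k-\nu)}{\Gamma(1-\nu)}|x|^{\nu-k}v.
\end{equation}
In other words, the terms in which $v$ is differentiated may be dropped. If $n$
is odd, then $J=k-1$, and this is Leibniz' rule. If $n$ is even, then $J=k-1/2$,
and
\[
w(x)=\frac1{2\sqrt\pi}\int_0^\infty\frac{V^{(J-1)}(x)-V^{(J-1)}(x-y)}{y^{3/2}}\,dy.
\]
Both $v$ and $V^{(J-1)}-q^{(J-1)}v$ are nondecreasing. So the numerator is at
least $v(x)\{q^{(J-1)}(x)-q^{(J-1)}(x-y)\}$, which proves (\ref{drop}).

We have $\p_\a e_\xi(\a,0)=(k-1)\xi^k\a^{-k}(\a-\xi)^{k-2}$ for $\xi<\a$. Taking
$-1/\xi$ as the variable of integration in $I^{k-1}w$, we obtain
\[
\sigma(\a)=\int_0^\a\p_\a e_\xi(\a,0)Z(\xi)\,d\xi,\qquad
Z(\xi)=\frac{w(-1/\xi)}{\Gamma(k)\xi^{2k}}\ge c_0\xi^{-k-\nu}v(-1/\xi).
\]
By (\ref{zint}), Fubini's theorem applies to $K_0[\sigma]$. Then (\ref{repro})
gives $K_0[\sigma]=\int e_\xi Z\,d\xi$, which is admissible and satisfies
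(\ref{pos}). If $v\equiv1$, all the inequalities are equalities. \hfill$\Box$

\medskip
The case $v\equiv1$ shows that $\Phi$ is admissible, and that
\begin{equation}\label{Phi}
\Phi(\a,\b)=c_0\int_\b^\a e_\xi(\a,\b)\xi^{-k-\nu}d\xi,\qquad
\Phi_\infty(\b)=\kappa\b^{-\nu}.
\end{equation}

\begin{prop}[Positivity principle]\label{prop:pos}
Let $\o\phi$ solve (\ref{IE}) with $\e=0$ and $\mu>0$. Then $\o\phi$ is
admissible on every cone on which it exists, and
\begin{equation}\label{frame}
\o\phi(\a,\b)\ge c_0\int_\b^\a\frac{e_\xi(\a,\b)}{\xi^{k+\nu}}Y(\xi,\b)\,d\xi,
\qquad Y(\xi,\b)=\mu+\int_1^\b\o\phi(\xi,\b')^pd\b'.
\end{equation}
\end{prop}
{\bf Proof.} By Lemmas \ref{lem:power} and \ref{lem:pos}, the right-hand side of
(\ref{IE}) is admissible whenever $\phi$ is. Admissibility is preserved under
convergence in $\|\cdot\|_\b$. So it passes to the limit in each step of the
contraction argument of section 3. The inequality follows from (\ref{pos}),
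(\ref{Phi}) and $\xi-\b'\le\xi$. \hfill$\Box$

\section{A priori estimate}
The next lemma says that, up to an error with short memory, the Duhamel term is
a multiple of $\Phi$. We set
\[
\eta=1-\nu,\qquad\Lambda(\tau)=e^{-\eta\tau}(1-e^{-\tau})^{-\nu}\quad(\tau>0).
\]

\begin{lem}\label{lem:slice}
With $\Psi$ and $A$ as in (\ref{Psi}), we have
\[
\big\|K_{\b'}[(d')^{-1-\nu}\Psi]-\Psi_\infty\Phi\big\|_\b
\le CA\,\Lambda\big(\log(\b/\b')\big)\quad\mbox{for}\ 0<\b'<\b.
\]
\end{lem}
{\bf Proof.} For $\b'>\b/2$, use (\ref{crude}) and $|\Psi_\infty|\le CA$. Let
$\b'\le\b/2$. By (\ref{Psi}),
\[
(d')^{-1-\nu}|\Psi-\Psi_\infty|\le CA(\b')^\eta(d')^{-2}.
\]
By Lemma \ref{lem:basic} (i) with $\gamma=1$, the contribution of
$\Psi-\Psi_\infty$ is at most $CA(\b'/\b)^\eta$.

For the contribution of $\Psi_\infty$, Lemma \ref{lem:pos} gives
\[
K_{\b'}[(d')^{-1-\nu}]-\Phi
=c_0\int_\b^\a e_\xi\{(\xi-\b')^{-k-\nu}-\xi^{-k-\nu}\}d\xi.
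\]
The expression in braces lies between $0$ and $C(\b'/\b)\xi^{-k-\nu}$. Also,
$e_\xi$ is nonnegative and nondecreasing in $\a$. So the norm of this difference
is at most $C(\b'/\b)\|\Phi\|_\b$. \hfill$\Box$

\medskip
We now use the variable $a=\log\b$. For a solution of (\ref{IE}), we put
\[
N(a)=\|\phi\|_\b,\qquad M(a)=\mu+\int_1^\b F(\phi_\infty(\b'))\,d\b',
\qquad\mbox{so that}\quad M'=F(\b^\nu\phi_\infty).
\]
Lemma \ref{lem:slice} with $\psi=0$ and (\ref{free}) yield
\begin{equation}\label{rho}
\|\phi-M(a)\Phi\|_\b\le\rho(a):=C\e e^{-a}+C\int_0^a\Lambda(a-a')N(a')^pda'.
\end{equation}
The function $\rho$ is continuous. By (\ref{Phi}),
\begin{equation}\label{ODE0}
N\le C|M|+\rho,\qquad|\b^\nu\phi_\infty-\kappa M|\le\rho.
\end{equation}

\section{Lower bound of the lifespan}
We fix a small $\delta>0$, independent of $\e$ and $\mu$. The constants $C$ in
this section do not depend on $\delta$.

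\begin{prop}\label{prop:slow}
{\rm(i)} Let $\mu=0$, and let $\e$ be small. The solution of (\ref{IE}) exists
up to a first value $a=a_\e$ at which $M=\delta$, and
\begin{equation}\label{small}
N\le C\delta\quad\mbox{on}\ [0,a_\e],\qquad\int_0^{a_\e}N^pda\le C\delta.
\end{equation}
Moreover, $\e^{p(p-1)}a_\e$ tends to the right-hand side of (\ref{limit}).

{\rm(ii)} There is $\mu=\mu(\e)\in(0,\delta)$ for which the comparison solution
$\o\phi$ exists on $[0,a_\e]$, satisfies (\ref{small}), and has
$\o M(a_\e)=\delta$. Here $\o M$ is the function $M$ associated with $\o\phi$.
\end{prop}
{\bf Proof.} (i) Put $a_0=(\log\e)^2$ and $y(a)=\|\phi-\e\phi^0\|_\b$. By
(\ref{free}) and (\ref{crude}),
\[
y(a)\le C\e^p+C(1+a_0)\sup_{[0,a]}y^p\quad\mbox{for}\ a\le a_0.
\]
Hence the solution exists on $[0,a_0]$, with $y\le C\e^p$ and
$N\le C\e e^{-a}+C\e^p$. Using (\ref{free}) again, we get
\[
M(a_0)=\e^p\int_1^{e^{a_0}}F(\phi^0_\infty)\,d\b+O(\e^{2p-1}+a_0\e^{p^2})
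=\left(\frac{m_0}2+o(1)\right)\e^p.
\]
For $a\ge a_0$, the term $C\e e^{-a}$ and the integral over $[0,a_0]$ in
(\ref{rho}) are at most $C\e^{p^2}$, and so at most $CM(a_0)^p$. This is seen by
splitting the integral at $a_0/2$.

Suppose that $0<M\le2\delta$ and $\rho\le\kappa M/2$ on $[a_0,a]$. By
(\ref{ODE0}), $M$ is increasing and $N\le CM$ there. Since $\Lambda$ is
integrable, (\ref{rho}) gives
\[
\rho(a)\le CM(a)^p\le\kappa M(a)/4
\]
if $\delta$ is small. By continuity, these bounds hold and the solution exists
until $M=2\delta$. On that interval,
\begin{equation}\label{ODE}
M'=\kappa^pM^p\big(1+O(M^{p-1})\big).
\end{equation}
This proves (\ref{small}), because $N^p\le CM'$ for $a\ge a_0$. Integrating
(\ref{ODE}), we find
\[
a_\e-a_0=\frac{M(a_0)^{1-p}}{(p-1)\kappa^p}+O(|\log\e|)
\]
for fixed $\delta$, which gives the limit.

(ii) For $\e=0$ and $0<\mu\le\delta$, we have $\o M(0)=\mu$ and $\rho(0)=0$. So
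the argument leading to (\ref{ODE}) applies with $a_0=0$. The value of $a$ at
which $\o M=\delta$ is continuous in $\mu$. It vanishes for $\mu=\delta$, and it
tends to infinity as $\mu\to0$. Hence it equals $a_\e$ for some $\mu$.
\hfill$\Box$

\medskip
Put $b=\exp(a_\e)$. Lemma \ref{lem:ident} gives the lower bound
\begin{equation}\label{lower}
T(\e)+t_0\ge b.
\end{equation}

\section{Upper bound of the lifespan}
Theorem \ref{thm:main} follows from (\ref{lower}), Proposition \ref{prop:slow}
and the next proposition.

\begin{prop}
There is a constant $C$, independent of $\e$, such that $T(\e)+t_0\le Cb$ for
all small $\e$.
\end{prop}
{\bf Proof.} Let $\phi$ and $\o\phi$ be the solutions in Proposition
\ref{prop:slow}, and put $D(a)=\|\phi-\o\phi\|_\b$. We first show that they are
close up to $a=a_\e$. Lemma \ref{lem:slice} and (\ref{small}) give, on
$[0,a_\e]$,
\begin{equation}\label{diff}
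D(a)\le C|M(a)-\o M(a)|+C\e e^{-a}+C\delta^{p-1}\int_0^a\Lambda(a-a')D(a')\,da'.
\end{equation}
Since $M(a_\e)=\o M(a_\e)$, we also have
\[
|M(a)-\o M(a)|\le C\delta^{p-1}\int_a^{a_\e}D(a')\,da'.
\]
Multiply (\ref{diff}) by $e^{\eta a/2}$ and take the supremum. The function
$e^{\eta\tau/2}\Lambda(\tau)$ is integrable, so for small $\delta$ we obtain
\begin{equation}\label{forget}
D(a)\le C\e e^{-\eta a/2}\quad\mbox{on}\ [0,a_\e].
\end{equation}

We now replace $\phi$ and $\o\phi$ by $b^\nu\phi(b\a,b\b)$ and
$b^\nu\o\phi(b\a,b\b)$, and rescale $u$ accordingly. This leaves $\Phi$
unchanged. The lower limit $1$ in (\ref{IE}) and (\ref{frame}) becomes $1/b$,
and $a=a_\e$ corresponds to $\b=1$. We have to show that the rescaled solution
ceases to exist before a time independent of $\e$. Let $L>2$ be a constant to be
chosen in the third step. Constants $C_L$ depend on $L$ and $\delta$, but not
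on $\e$.

\vskip10pt\noindent
{\bf [The 1st step] Iteration for the positive solution.}

Put $y(\b)=Y(2\b,\b)$, with $Y$ as in (\ref{frame}). The function $Y$ is
nondecreasing in both variables. By (\ref{Psi}) and (\ref{small}),
\[
y(1)=\delta-\int_{1/b}^1\{\o\phi_\infty(\b')^p-\o\phi(2,\b')^p\}d\b'
\ge\delta-C\delta^p\ge\frac\delta2.
\]
Restricting the integral in (\ref{frame}) to $2\b\le\xi\le3\b$, we get
\[
\o\phi(\a,\b)\ge\o\phi(3\b,\b)\ge c_1\b^{-\nu}y(\b)\quad\mbox{for}\ \a\ge3\b,
\]
where $c_1=c_1(n)>0$. As long as $\o\phi$ exists, it follows that
\[
y(2\b)\ge y(\b)+\int_\b^{4\b/3}\o\phi(4\b,\b')^pd\b'
\ge y(\b)+c_1^p\log\frac43\cdot y(\b)^p.
\]
The sequence defined by this recursion, starting from $\delta/2$, grows faster
than any geometric sequence. So there is $j=j(L,\delta)$, independent of $\e$,
such that $\o\phi_\infty(2^j)>2^jL$ if $\o\phi$ exists up to $\b=2^j$.

Suppose that $\o\phi_\infty(\b)\le L\b$ on an interval $[1,\b_1]\subset[1,2^j]$.
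Then $0\le\o\phi\le2^jL$ there, because $\o\phi$ is admissible. Hence
$|F(\o\phi)|\le C_L\|\o\phi\|_{\b'}\,d'/\a'$ on the cone $\b'$. Applying Lemma
\ref{lem:slice} for $\b'\le1$ and Lemma \ref{lem:basic} (ii) for $\b'\ge1$, we
obtain
\[
\|\o\phi\|_\b\le C+C_L\int_1^\b(\b-\b')^{-\nu}\|\o\phi\|_{\b'}\,d\b'.
\]
The singular Gronwall inequality bounds $\|\o\phi\|_\b$, so $\o\phi$ continues.
We may assume $\o\phi_\infty(1)\le1$, as $\delta$ is small. Consequently there
is $\b_1\in(1,2^j]$ such that
\begin{equation}\label{big}
\o\phi_\infty(\b_1)=L\b_1,\qquad\|\o\phi\|_\b\le C_L\quad\mbox{on}\ [1,\b_1].
\end{equation}

\vskip10pt\noindent
{\bf [The 2nd step] Comparison argument.}

Let $1\le\b\le\b_1$. As long as $\|\phi-\o\phi\|_\b\le1$, Lemma \ref{lem:slice},
(\ref{forget}) and $M(a_\e)=\o M(a_\e)$ yield
\[
\|\phi-\o\phi\|_\b\le C\e+C_L\int_1^\b(\b-\b')^{-\nu}\|\phi-\o\phi\|_{\b'}\,d\b'.
\]
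Thus $\|\phi-\o\phi\|_\b\le C_L\e$. For small $\e$, the solution $\phi$
therefore exists up to $\b_1$, and
\begin{equation}\label{big2}
\|\phi\|_\b\le C_L\ \ \mbox{on}\ [1,\b_1],\qquad
\phi_\infty(\b_1)-\phi_\infty(1)\ge(L-2)\b_1.
\end{equation}

\vskip10pt\noindent
{\bf [The 3rd step] Negative energy on a light cone.}

Define
\[
\U=\frac{k(k-1)}{d^2}\phi^2-\frac{2|\phi|^{p+1}}{(p+1)d^{1+\nu}},\qquad
B(\b)=\int_\b^\infty(\phi_\a^2+\U)\,d\a.
\]
For $\a>\b\ge1$, we integrate (\ref{null}) along the incoming ray. This ray lies
in $t>t_0/b$ when $\e$ is small, so
\[
\phi_\a(\a,\b)=\int_0^\b\left\{\frac{F(\phi(\a,\b'))}{(\a-\b')^{1+\nu}}
-\frac{k(k-1)\phi(\a,\b')}{(\a-\b')^2}\right\}d\b'.
\]
Both bounds in (\ref{small}), together with (\ref{big2}), give
\begin{equation}\label{cone}
|\phi_\a|\le\frac{C_L}\a\left(1+\log_+\frac1d\right),\qquad
|\U|\le\frac{C_L}{\a^{1+\nu}}\quad\mbox{for}\ 1\le\b\le\b_1.
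\end{equation}
For $\b=1$ the constants do not depend on $L$. So $B(1)\le C_*$, with $C_*$
independent of $L$ and $\e$.

Equation (\ref{null}) implies the conservation law
\begin{equation}\label{cons}
\p_\b(\phi_\a^2+\U)+\p_\a(\phi_\b^2+\U)=0.
\end{equation}
We justify its integrated form, and the virial identity below, in the usual way.
The functions $u$ and $w$ in Lemma \ref{lem:ident} solve linear equations with
sources in $L^1_{loc}L^2$, so they can be approximated by smooth radial
solutions. For those we have $\phi=O(r^k)$, and no term appears on the axis.

Integrate (\ref{cons}) over $1<\b<\b_1$, $\b<\a<\a_1$. By the Schwarz
inequality,
\[
\int_1^{\b_1}\phi_\b(\a_1,\b)^2d\b\ge\frac{\{\phi(\a_1,\b_1)-\phi(\a_1,1)\}^2}{\b_1}.
\]
Letting $\a_1\to\infty$ and using (\ref{big2}), we get
$B(\b_1)\le C_*-(L-2)^2$. We fix $L$ so large that
\begin{equation}\label{neg}
B(\b_1)\le-2.
\end{equation}
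From now on we write $C$ for $C_L$.

\vskip10pt\noindent
{\bf [The 4th step] Concavity argument inside the cone.}

We adapt the method of Levine \cite{Le} to the region $r<t-\b_1$. Write
$\phi=2^{-\nu}r^ku$ in this region also. By Lemma \ref{lem:ident}, this agrees
with the previous function on the boundary $\b=\b_1$. All $r$-integrals below
are over $(0,t-\b_1)$, and $t$ is less than the rescaled lifespan.

By (\ref{cons}),
\[
E(t):=\int\left\{\frac12(\phi_t^2+\phi_r^2)+2\U\right\}dr
=\int_{\b_1}^{2t-\b_1}(\phi_\a^2+\U)(\a,\b_1)\,d\a.
\]
By (\ref{cone}) and (\ref{neg}), we have $E(t)\le C$ for all $t$, and
$E(t)\le-1$ for $t\ge t_1$. Here $t_1$ is independent of $\e$.

Let $\vartheta(t)$ be the value of $\phi^2$ at $r=t-\b_1$. By (\ref{big2}),
$\vartheta\le C_1$ with $C_1$ independent of $\e$. Put
\[
X(t)=\int\phi^2dr,\qquad W(t)=\int\phi\phi_t\,dr-\frac{\vartheta(t)}2.
\]
Then $X(\b_1)=W(\b_1)=0$ and $X'=2W+2\vartheta$. The equation reads
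$\phi_{tt}-\phi_{rr}+2\p_\phi\U=0$. In $W'$, the boundary term
$\phi(\phi_t+\phi_r)$ cancels $\vartheta'/2$. Since
$\phi\,\p_\phi\U\le(p+1)\U$, we obtain
\begin{equation}\label{virial}
W'=\int(\phi_t^2-\phi_r^2-2\phi\,\p_\phi\U)\,dr
\ge\frac{p+3}2\int\phi_t^2dr-(p+1)E.
\end{equation}
Thus $W'\ge-C$ for all $t$, and $W'\ge1$ for $t\ge t_1$.

So there is $t_2\ge t_1$, independent of $\e$, such that
$W\ge\max\{1,8C_1/(p-1)\}$ for $t\ge t_2$. If the solution does not exist beyond
$t_2$, we are done. Otherwise, $W(t)\le W(t_2)+C$ for $t\le t_2$, and hence
\[
0<X(t_2)\le CW(t_2).
\]
For $t\ge t_2$ we have $2W\le X'\le(p+7)W/4$. By (\ref{virial}) and the Schwarz
inequality,
\[
W'\ge\frac{p+3}2\cdot\frac{W^2}X\ge\lambda\frac{WX'}X,\qquad
\lambda=\frac{2(p+3)}{p+7}>1.
\]
Therefore $WX^{-\lambda}$ is nondecreasing, and
$X'\ge2W(t_2)\{X/X(t_2)\}^\lambda$. It follows that $X$ cannot remain finite up
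to the time
\[
t_2+\frac{X(t_2)}{2(\lambda-1)W(t_2)}\le C.
\]
But $X(t)\le C\|u(t)\|_{L^2}^2$ is finite while the solution exists. Undoing the
scaling, we conclude that $T(\e)+t_0\le Cb$. This proves the proposition, and
with it Theorem \ref{thm:main}. \hfill$\Box$

\end{document}
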